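\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}
\title[The algebraic closure of the field of $E$-values]{Diophantine approximation\\
in the algebraic closure\\ of the field of $E$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be the algebraic closure of the field generated by the values of
$E$-functions at algebraic points. We prove the Subspace Theorem for linear forms
with coefficients in $\Omega$, outside a set of heights of density zero on the
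doubly logarithmic scale. It follows that every real transcendental number in
$\Omega$, e.g.\ $e^{\sqrt2}$ or $\sqrt[3]{1+e}$, satisfies Wirsing's conjecture in
every degree. It also follows that Sturmian numbers and Champernowne's number are
transcendental over the field of $E$-values.
\end{abstract}

\maketitle

\section{Introduction}
For a real number $\xi$ and an integer $d\geq1$, let $\mu_d(\xi)$ be the supremum of
those $\mu$ for which
\[
0<|\xi-\beta|<H(\beta)^{-\mu}
\]
holds for infinitely many algebraic $\beta$ of degree at most $d$, where $H(\beta)$
is the na\"ive height. In~\cite{Mar}, Marcovecchio bounded $\mu_d(\log r)$ from above
for certain rational numbers $r$, by means of explicit simultaneous approximations to
the powers of $\log r$. For instance, he obtained $\mu_2(\log2)<12.8417$. What one
expects of a classical transcendental constant is
\begin{equation}\label{expected}
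\mu_d(\xi)=d+1 .
\end{equation}
For $d=1$ this was recently proved for $\pi$~\cite{OAI} and for the logarithms of
positive rational numbers other than $1$~\cite{LJZ}; see~\cite{Ch26} for algebraic
arguments. For $d\geq2$ it is not known for any logarithm. The lower bound
$\mu_d(\xi)\geq d+1$ for all real transcendental $\xi$ is Wirsing's
conjecture~\cite{Wi}. It is due to Dirichlet for $d=1$, and to Davenport and
Schmidt~\cite{DS67} for $d=2$.

One may also study $|\gamma-\log\beta|$ with $\gamma$ algebraic and fixed, and with
$\beta$ varying. This is the problem of approximating $e^\gamma$, which is the value
of an $E$-function. Popken~\cite{Po} proved (\ref{expected}) for $e$. For irrational
values at rational points of $E$-functions with rational coefficients, the equality
$\mu_1=2$ was stated by Chudnovsky~\cite{Ch84}, and proved by Fischler and
Rivoal~\cite{FR1} after work of Zudilin~\cite{Zu}. As soon as an algebraic
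irrationality enters, the upper bounds in the literature grow with its degree
(see~\cite{Ma32}, \cite{FR2} and~\cite{FR3}).

In this paper we obtain the expected exponents, at almost all heights, on a whole
algebraically closed field. Let $\Omega\subset\C$ be the algebraic closure of the
field generated by the values of all $E$-functions at all algebraic points. We call
$\mathcal Q\subset[3,\infty)$ \emph{thin} if the set of integers $[\log\log Q]$,
$Q\in\mathcal Q$, has upper Banach density zero. This means that every interval of
length $L$ contains $o(L)$ of these integers, uniformly as $L\to\infty$. Our
Theorems 6.1 and 6.2 say that the Subspace Theorem of Schmidt and
Schlickewei~\cite{Sc,Sl} holds for linear forms with coefficients in $\Omega$,
outside a thin set of heights. For every real transcendental $\theta\in\Omega$ and
every $\varepsilon>0$ we deduce that
\begin{equation}\label{twosided}
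X^{-d-1-\varepsilon}<\min_{\deg\beta\leq d,\ H(\beta)\leq X}|\theta-\beta|
<X^{-d-1+\varepsilon}
\end{equation}
for all $X$ outside a thin set. With no exceptional set, we have
\begin{equation}\label{wirsing}
d+1\leq\mu_d(\theta)\leq c(\theta)\,d\qquad(d=1,2,\dots),
\end{equation}
so that Wirsing's conjecture holds on $\Omega$.

This falls short of (\ref{expected}). We cannot remove the thin set, and we prove
nothing about $\mu_d(\log2)$ itself. Our theorem stands to (\ref{expected}) much as
Schneider's theorem~\cite{Sn} on algebraic numbers stands to Roth's.

The proof has two steps. The first uses Chudnovsky's graded Pad\'e approximations,
in the spirit of~\cite{Zu} and~\cite{FR1}, together with Shidlovskii's zero
estimate~\cite{Sh}. We show that if a linear system over $\Omega$ has far fewer
equations than unknowns, then it has very good approximate integer solutions at
every scale, and that these can be chosen to span \emph{one fixed} rational
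subspace. The statement is not sharp, and for this reason it passes to algebraic
extensions. The second step makes it sharp. We put it in place of Siegel's lemma in
the method of Faltings and W\"ustholz~\cite{FW}, where the law of large numbers makes
the proportion of equations as small as we please. The auxiliary polynomials so
obtained are too large for Roth's lemma. However, since their span is fixed, it
suffices to apply Faltings' geometric product theorem to a single element of that
span.

The paper is organized as follows. Section 2 describes $\Omega$ in terms of
$E$-functions with rational coefficients. Section 3 contains the zero estimate, and
section 4 the construction of the approximate solutions. In section 5 we prepare the
two tools needed from~\cite{Fa} and~\cite{FW}. The main result is proved in section 6.
In section 7 we derive (\ref{twosided}) and (\ref{wirsing}), and show that Sturmian
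numbers and Champernowne's number do not belong to $\Omega$. For example,
\[
e,\qquad e^{\sqrt2},\qquad 0.12345678910111213\dots
\]
are algebraically independent.

Throughout, $|x|$ is the largest modulus of the coordinates of a vector, or of the
coefficients of a polynomial.

\section{$E$-functions and their values}
An $E$-function is a series $\sum_{k\geq0}a_kz^k/k!\in\Qbar[[z]]$ with the following
two properties. It satisfies a non-zero linear differential equation over $\Qbar(z)$.
Moreover, for some $C$, the conjugates of $a_k$ and a common denominator of
$a_0,\dots,a_k$ are at most $C^{k+1}$ in modulus. The coefficients then lie in a number
field. The $E$-functions form a ring, which is stable under differentiation, under
$z\mapsto\alpha z$ for $\alpha\in\Qbar$, and under conjugation of the coefficients.

We call a column vector $f$ of $E$-functions in $\Q[[z]]$ \emph{admissible} if
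$f'=Af$ for some matrix $A$ over $\Q[z,1/z]$. Direct sums and tensor products of
admissible vectors are admissible. Hence the rational linear combinations of the
coordinates of the vectors $f(1)$ form a ring $\mathbf E\supset\Q$, and any finite
subset of $\mathbf E$ comes from a single $f$. Let $\mathbf F$ be the field of
fractions of $\mathbf E$.

\begin{lemma}
$\Omega$ is the algebraic closure of $\mathbf F$ in $\C$.
\end{lemma}
\begin{proof}
It suffices to show that $F(1)$ is a $\Qbar$-linear combination of elements of
$\mathbf E$ for every non-zero $E$-function $F$. We use Theorem 1.5 of
Beukers~\cite{Be}. It states that a vector of $E$-functions which are linearly
independent over $\Qbar(z)$, and satisfy a first order linear system over $\Qbar(z)$,
equals $M\varphi$, where $M$ is a matrix over $\Qbar[z]$ and $\varphi$ is a vector of
$E$-functions satisfying a system over $\Qbar[z,1/z]$. We apply this to
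$(F,F',\dots,F^{(k-1)})$, where $k$ is the least order of an equation for $F$.

Let $(\omega_a)$ be a basis of a number field containing the coefficients of $\varphi$
and of its system. Write $\varphi=\sum\omega_a\varphi_a$, where the $\varphi_a$ have
rational coefficients. Each $\varphi_a$ is a linear combination of conjugates of
$\varphi$, so its coordinates are $E$-functions. Expanding the system in the basis
$(\omega_a)$ shows that the $\varphi_a$ together form an admissible vector.
\end{proof}

\section{Graded Pad\'e approximations}
We fix an admissible vector $f$ of size $s$, with $f'=Af$, and $r\times N$ rational
matrices $J_1,\dots,J_s$. We put $J(y)=y_1J_1+\cdots+y_sJ_s$. In this section $c$
denotes various constants depending only on these data.

Let $g$ be an $s\times s$ matrix of indeterminates. Let $\mathcal P$ be the
$\Q$-space of column vectors of $N$ forms of degree $s^2$ in the entries of $g$, and
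let $n=\dim\mathcal P$. Using monomials we identify
$\mathcal E=\mathcal P\otimes\Q(z)$ with $\Q(z)^n$. The \emph{remainder} of
$P\in\mathcal E$ is
\[
RP=J\big(gf(z)\big)\,P(z,g).
\]
It consists of $r$ forms of degree $s^2+1$ in $g$. Raising the degree from $s^2$ to
$s^2+1$ multiplies the number of monomials by $2s^2/(s^2+1)<2$. Thus $R$ is a matrix
with at most $2rn/N$ rows, whose entries are rational linear combinations of the
coordinates of $f$.

Let $\nabla$ be the derivation of $\Q((z))[g]$ which extends ${\rm d}/{\rm d}z$ and
satisfies $\nabla g=-gA$. Since $\nabla(gf)=0$, we have
\begin{equation}\label{commute}
R(\nabla P)=\nabla(RP).
\end{equation}
In coordinates, $\nabla$ is the sum of ${\rm d}/{\rm d}z$ and a matrix over $\Q[z,1/z]$.

By a \emph{submodule} we mean a non-zero $\Q(z)$-subspace $\mathcal M\subset\mathcal E$
stable under $\nabla$. If the columns of $\mathbf B$ form a basis of $\mathcal M$, we
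write $\rho(\mathcal M)$ for the rank of $R\mathbf B$ over $\Q((z))$. In particular
\begin{equation}\label{ratio}
\rho(\mathcal E)/n\leq 2r/N .
\end{equation}
We let $\mathcal M(1)\subset\mathcal P$ be the space of values at $z=1$ of the elements
of $\mathcal M\cap\mathcal P[z,1/z]$. The latter is a free $\Q[z,1/z]$-module of rank
$\dim\mathcal M$, so that $\dim\mathcal M(1)\leq\dim\mathcal M$.

The next two lemmas follow Shidlovskii's argument~\cite[Chapter 3]{Sh}.

\begin{lemma}
Every submodule has a basis matrix $\mathbf B$ which contains the identity as a
maximal square submatrix, and whose entries are quotients of polynomials of degree at
most $c$.
\end{lemma}
\begin{proof}
Take any basis matrix $\mathbf B$ containing the identity, and write
$\nabla\mathbf B=\mathbf BA_1$. Near a suitable point of the disc $|z-1|<1$, let $\Psi$
be an invertible solution of $\Psi'=-A_1\Psi$. The columns of $\mathbf B\Psi$ are
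killed by $\nabla$, so they lie in a fixed $n$-dimensional space of holomorphic
vectors on the disc. The entries of $\mathbf B$ are, up to sign, quotients of maximal
minors of $\mathbf B\Psi$. All these minors lie in a fixed finite-dimensional space
$\mathcal H$ of holomorphic functions.

Fix a basis of the $\C(z)$-span of $\mathcal H$. The coordinates of the elements of
$\mathcal H$ in this basis lie in a finite-dimensional space of rational functions. A
rational function which is a quotient of two elements of $\mathcal H$ is also a
quotient of two such coordinates. Hence its degree is bounded.
\end{proof}

\begin{lemma}
Let $P\in\mathcal P[z]$ be non-zero, of degree at most $D$, with $RP=O(z^T)$. Let
$\mathcal M$ be the submodule generated by $P$, and let $k=\dim\mathcal M$. Then there
is an integer $\tau\geq0$ such that
\begin{equation}\label{zero}
\rho(\mathcal M)\,T+\tau\leq kD+c ,
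\end{equation}
and such that the vectors $(\nabla^jP)(1)$, $0\leq j<k+\tau$, span $\mathcal M(1)$.
Moreover $\dim\mathcal M(1)=k$.
\end{lemma}
\begin{proof}
Put $\rho=\rho(\mathcal M)$, and take $\mathbf B$ from Lemma 3.1. The vectors
$P,\dots,\nabla^{k-1}P$ form a basis of $\mathcal M$. Hence
$(P,\dots,\nabla^{k-1}P)=\mathbf B\mathbf X$, where $\mathbf X$ is an invertible square
submatrix of the left-hand side. Thus $\det\mathbf X$ is a non-zero Laurent polynomial
with no term of degree greater than $kD+c$.

Choose a non-zero minor of order $\rho$ of $R\mathbf B$. Multiplying $\mathbf B$ by a
common denominator of bounded degree puts this minor in a fixed finite-dimensional
space of power series. Its order at $0$ is therefore at most $c$. Complete the $\rho$
corresponding rows of $R\mathbf B$ by unit vectors to a square matrix $\mathbf Y$ whose
determinant is this minor, up to sign. By (\ref{commute}), $\rho$ rows of
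$\mathbf Y\mathbf X$ are $O(z^{T-c})$, and the others are $O(z^{-c})$. Hence
$\ord_0\det\mathbf X\geq\rho T-c$, and so
\[
\rho T+\ord_1\det\mathbf X\leq kD+c .
\]

Let $\tau$ be the order at $z=1$ of $w=P\wedge\cdots\wedge\nabla^{k-1}P$. Since
$\det\mathbf X$ is a coordinate of $w$, we get (\ref{zero}). As $\nabla$ is regular at
$1$, we have $(\nabla^\tau w)(1)=w^{(\tau)}(1)\neq0$. But $\nabla^\tau w$ is a sum of
exterior products of vectors $\nabla^jP$ with $j<k+\tau$. So $k$ of the values of these
vectors at $1$ are linearly independent.
\end{proof}

\section{Arithmetical properties}
The following theorem replaces Siegel's lemma in section 6. The essential point is
that $\mathcal K$ does not depend on $U$.

\begin{theorem}
Let $J$ be an $r\times N$ matrix with entries in an extension of $\mathbf F$ of degree
$\nu$ contained in $\C$. Suppose that $\nu r\leq\eta N$, where $0<\eta\leq1/10$. Then
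there is a non-zero subspace $\mathcal K\subset\Q^N$ which, for every sufficiently
large $U$, is spanned by vectors $p\in\Z^N$ satisfying
\[
|p|\leq e^{5\eta U},\qquad |Jp|\leq e^{-U}.
\]
\end{theorem}
\begin{proof}
We can write $J=\omega_1J^{(1)}+\cdots+\omega_\nu J^{(\nu)}$, with $\omega_a\in\C$ and
with matrices $J^{(a)}$ over $\mathbf E$. Let $J^*$ be obtained by stacking the
$J^{(a)}$. It has at most $\eta N$ rows, and $|Jp|\ll|J^*p|$. We write $J^*=J(f(1))$ in
the notation of section 3.

Among the submodules for which $\rho(\mathcal M)/\dim\mathcal M$ is least, choose one,
$\mathcal M$, of least dimension $k$. Put $\rho=\rho(\mathcal M)$. By (\ref{ratio}) we
have $\rho/k\leq2\eta$. For a proper submodule of $\mathcal M$ the corresponding ratio
is larger than $\rho/k$, hence at least $\rho/k+n^{-2}$. We fix
\[
0<\delta<\min\Big\{\frac1{n^2},\frac{\eta}{2(n+1)}\Big\}.
\]
Let $T$ be a large integer and $D=[(\rho/k+\delta)T]$. Below, $C$ denotes various
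constants independent of $T$.

Let $\mathbf B$ be a basis matrix of $\mathcal M$ with entries in $\Z[z]$. We look for
\[
P=\mathbf Bu,\qquad u=\sum_{h=0}^{D}\frac{D!}{h!}\,u_hz^h,\qquad u_h\in\Z^k,
\]
with $RP=O(z^T)$. Choose $\rho$ rows of $R\mathbf B$ which span its row space over
$\Q((z))$. It suffices that their products with $u$ be $O(z^{T+C})$. This gives
$\rho(T+C)$ linear equations in at least $(\rho+k\delta)T$ unknowns. Since the entries
of $R\mathbf B$ are $E$-functions in $\Q[[z]]$, the equations can be written with
integer coefficients of modulus at most $C^T$. Siegel's lemma gives a non-zero solution
with $|u_h|\leq C^T$. Then $|P|\leq C^TD!$. The coefficient of $z^i$ in $RP$ is at most
$C^{T+i}D!/i!$, and vanishes for $i<T$. Hence $|RP|\leq C^TD!/T!$ on $|z|\leq2$.

We apply Lemma 3.2 to $P$, whose degree is at most $D+C$. By (\ref{zero}) and the
choice of $\delta$, for large $T$ the submodule generated by $P$ is $\mathcal M$ itself.
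Therefore $\tau\leq n\delta T+C$.

Choose integers $q\geq1$ and $a\geq0$ such that $qz^aA$ has entries in $\Z[z]$, and put
$P_j=(qz^a\nabla)^jP$. The vectors $P_j(1)$, $0\leq j<k+\tau$, have integer
coefficients and span $\mathcal M(1)$. Each application of $qz^a\nabla$ multiplies the
size of the coefficients by at most $CT$. The same holds for the maximum of the
remainder, by (\ref{commute}) and Cauchy's inequality on the discs $|z|\leq2-i/j$,
$0\leq i\leq j$. Thus
\begin{equation}\label{sizes}
|P_j(1)|\leq C^TD!\,T^j,\qquad |(RP_j)(1)|\leq C^TD!\,T^j/T!,
\end{equation}
where $D+j\leq\frac52\eta T+C$.

It remains to specialize $g$ to the identity matrix $I$. Let $\kappa$ be the least
order of vanishing at $g=I$ of a non-zero element of $\mathcal M(1)$. Choose a partial
derivative $\partial$ of order $\kappa$ in $g$ such that
\[
\mathcal K=\{(\partial Q)(I):Q\in\mathcal M(1)\}\neq0 .
\]
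This space does not depend on $T$. For $Q\in\mathcal M(1)$ the derivatives of lower
order vanish at $I$, so Leibniz's formula gives
\[
J^*\cdot(\partial Q)(I)=\partial\big(J(gf(1))\,Q\big)(I).
\]
By (\ref{sizes}), for large $T$ the space $\mathcal K$ is spanned by integer vectors $p$
with $|p|\leq T^{3\eta T}$ and $|Jp|\leq T^{-(1-3\eta)T}$. We take the least $T$ with
$(1-3\eta)T\log T\geq U$, and note that $3/(1-3\eta)<5$.
\end{proof}

\section{Filtrations and the product theorem}
Let $S$ be a finite set of places of $\Q$ containing $\infty$. Let $K_\infty$ be a
subfield of $\C$, and let $K_v$ be a number field for the other $v\in S$. Let $V$ be a
finite-dimensional $\Q$-space. Suppose that for each $v\in S$ we are given a basis of
$V\otimes K_v$ whose elements carry real weights. The spans of the basis elements of
weight at least $t$, for $t\in\R$, form a filtration.

This induces filtrations on the subspaces, quotients and tensor powers of $V$. For a
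non-zero space $V'$ so obtained, let $\lambda_v(V')$ be the mean of the jumps of the
filtration of $V'\otimes K_v$, counted with multiplicity. We put
$\lambda=\sum_v\lambda_v$. The function $\lambda\cdot\dim$ is additive in exact
sequences. One calls $V$ \emph{semistable} if $\lambda(V')\leq\lambda(V)$ for all
non-zero $\Q$-subspaces $V'$.

Faltings and W\"ustholz proved that, for vector spaces over a field of characteristic
zero with finitely many filtrations defined over that field, a tensor product of
semistable spaces is semistable~\cite[Theorem 4.1]{FW}. We need the following
consequence.

\begin{lemma}
If $V$ is semistable, then $\lambda(V')\geq D\lambda(V)$ for every non-zero quotient
$V'$ of $V^{\otimes D}$ defined over $\Q$.
\end{lemma}
\begin{proof}
By additivity, it is enough to show that $V^{\otimes D}$ is semistable.

Suppose first that all the filtrations are defined over a Galois number field $K$. We
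equip $V\otimes K$ with all their conjugates. The largest subspace on which $\lambda$ is
maximal is unique, hence defined over $\Q$. So $V\otimes K$ is semistable, and the
theorem just quoted applies.

In general we specialize the basis at $\infty$. For a subspace $V'$ of dimension $k$,
the number $k\lambda_\infty(V')$ is the least weight of an exterior product of basis
elements occurring in a generator of $\bigwedge^kV'$. Let $\mathcal A$ be the
$\Q$-algebra generated by the entries of the basis matrix and of its inverse. For all
rational $V'\subset V$, the coordinates of that generator lie in one finite-dimensional
$\Q$-space $\Lambda\subset\mathcal A$.

There is a homomorphism $\mathcal A\to\Qbar$ which is injective on $\Lambda$. Indeed,
$\mathcal A$ is finite over a polynomial ring over $\Q$, and the norms of the elements
of $\Lambda$ are polynomials of bounded degree. Choose an algebraic point at which no
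non-zero rational polynomial of that degree vanishes, and extend evaluation at this
point to $\mathcal A$. Since every element of $\mathcal A$ divides its norm, this
homomorphism has the required property.

The specialization does not change $\lambda$ on the subspaces of $V$. Hence $V$, and
then $V^{\otimes D}$, are semistable for the specialized filtrations. On the subspaces
of $V^{\otimes D}$ specialization can only increase $\lambda$, and it does not change
$\lambda(V^{\otimes D})$. The lemma follows.
\end{proof}

Let $F\neq0$ be a multihomogeneous polynomial on $(\PP^t)^m$, of degrees
$d_1,\dots,d_m$. Its \emph{index} at a point is the least value of $\sum s_i/d_i$ such
that some partial derivative of $F$, of order $s_i$ in the $i$-th block of variables,
does not vanish there. We use Faltings' product theorem~\cite[Theorem 3.1]{Fa} in the
following form (see~\cite[\S1]{Ev}).

\begin{theorem}[Faltings]
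Let $t\geq1$, $m\geq2$ and $\varepsilon>0$. There is $\omega$ with the following
property. If $d_i/d_{i+1}\geq\omega$ for all $i<m$, then the points where $F$ has index
at least $\varepsilon$ lie in a finite union of product subvarieties
$Z_1\times\cdots\times Z_m\neq(\PP^t)^m$.
\end{theorem}

Let $Z\subset\PP^{u-1}$ be a geometrically irreducible variety over $\Q$, with
homogeneous coordinate ring $\mathcal R=\bigoplus\mathcal R_D$.

\begin{lemma}
There are an integer $\gamma\geq0$ and finitely many derivations of
$\Z[X_1,\dots,X_u]$, which raise degrees by $\gamma$ and preserve the ideal of $Z$, with
the following property. Given $m\geq2$ and $\varepsilon>0$ there is $\omega$ such that,
whenever $D_i/D_{i+1}\geq\omega$ for all $i<m$ and
\[
0\neq P\in\mathcal R_{D_1}\otimes\cdots\otimes\mathcal R_{D_m},
\]
there is a proper closed subset $Z'\subset Z$ for which the following holds. For all
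$y_1,\dots,y_m\in Z\setminus Z'$ we have $\mathfrak dP(y_1,\dots,y_m)\neq0$ for some
composite $\mathfrak d$ of the derivations, with $s_i$ factors in the $i$-th block and
$\sum s_i/D_i<\varepsilon$.
\end{lemma}
\begin{proof}
If $Z$ is a point, no derivation is needed. Let $t=\dim Z\geq1$, and choose linear
forms $T_0,\dots,T_t$ such that $\mathcal R$ is finite over $\Q[T_0,\dots,T_t]$. Choose a
non-zero form $G(T_0,\dots,T_t)$, of degree $\gamma+1$, such that the cone over $Z$ is
\'etale over $G\neq0$, and such that each $G\,\partial X_a/\partial T_j$ is represented
by a form with integer coefficients. These forms define liftings of the derivations
$G\,\partial/\partial T_j$ to $\Z[X_1,\dots,X_u]$.

The ring $\mathcal R^{\otimes m}$ is a domain, and is finite of degree $b=(\deg Z)^m$
over the polynomial ring in $m$ copies of the $T_j$. The norm $F$ of $P$ is non-zero, has
degrees $bD_i$, and is divisible by $P$.

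Suppose that no $G(y_i)$ is zero, and that all the values
$\mathfrak dP(y_1,\dots,y_m)$ in question vanish. The $T_j$ are local coordinates at each
$y_i$. Hence $F$ has index at least $\varepsilon/b$ at the image of $(y_1,\dots,y_m)$ in
$(\PP^t)^m$. By Theorem 5.1, this image lies in one of finitely many proper products. We
take for $Z'$ the union of $\{G=0\}$ and the inverse images of their proper factors.
\end{proof}

\section{The main result}
Bounded sets and finite unions of thin sets are thin. Thinness is preserved by the maps
$Q\mapsto cQ^a$ with $a,c>0$. A thin set contains no sequence $Q_k\to\infty$ for which
$\log Q_{k+1}/\log Q_k$ is bounded.

Let $S$ be as above. For each $v\in S$, let $L_{v,1},\dots,L_{v,n}$ be linearly
independent linear forms in $n$ variables. For $v=\infty$ their coefficients lie in
$\Omega$. For a prime $v=p$ they are algebraic numbers in $\overline{\Q}_p$, with
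$|p|_p=1/p$.

\begin{theorem}
Let $c_{v,i}$ be real numbers with $\sum_{v,i}c_{v,i}>0$. There is a proper subspace
$W\subset\Q^n$ such that the set of $Q\geq3$ for which the system
\begin{equation}\label{system}
|L_{v,i}(x)|_v\leq Q^{-c_{v,i}}\qquad(v\in S,\ i=1,\dots,n)
\end{equation}
has a solution $x\in\Z^n\setminus W$ is thin.
\end{theorem}
\begin{proof}
Let $K_v$ be generated by the coefficients of the $L_{v,i}$, over $\mathbf F$ if
$v=\infty$ and over $\Q$ otherwise. By Lemma 2.1,
\[
\nu=[K_\infty:\mathbf F]+\sum_{v\neq\infty}[K_v:\Q]
\]
is finite.

\emph{The subspace.} We give $L_{v,i}$ the weight $c_{v,i}$. Among the non-zero spaces
of rational linear forms choose one, $V$, for which $\lambda_0=\lambda(V)$ is largest.
Then $V$ is semistable, and $\lambda_0\geq\frac1n\sum c_{v,i}>0$. Let $W$ be the set of
common zeros of $V$.

Let $X_1,\dots,X_u$ be a basis of $V$ with integer coefficients. For each $v$ let
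$M_{v,1},\dots,M_{v,u}$ be a basis of $V\otimes K_v$ adapted to the filtration, with
weights $d_{v,j}$. Fix $B\geq1$ with all $|d_{v,j}|\leq B$. A solution $x\notin W$ of
(\ref{system}) gives a non-zero vector $y=(X_1(x),\dots,X_u(x))\in\Z^u$ with
\begin{equation}\label{small}
|M_{v,j}(y)|_v\ll Q^{-d_{v,j}},\qquad |X_j(x)|_v\ll Q^B .
\end{equation}
We fix $0<\varepsilon\leq1/10$, and then $m\geq2$, such that
\begin{equation}\label{choice}
\big((2B+1)|S|+10B\big)\varepsilon<\lambda_0,\qquad
\frac{\nu B^2}{\varepsilon^2m}\leq\frac\varepsilon2 .
\end{equation}

\emph{The variety.} Suppose that the theorem fails. Then for each $k$ in a set of
integers of positive upper Banach density there are $Q_k$ and $y_k$ as in
(\ref{small}), with $[\log\log Q_k]=k$. Let $Z\subset\PP^{u-1}$ be a minimal closed
subset, defined over $\Q$, such that $\{k:y_k\in Z\}$ has positive upper Banach density.
Call this density $\delta$.

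Since the density is subadditive, $Z$ is irreducible over $\Q$. Its rational points are
dense, so it is geometrically irreducible. For every proper closed $Z'\subset Z$, the set
$\{k:y_k\in Z'\}$ has density zero, because the closure of the rational points of $Z'$ is
defined over $\Q$.

We take $\gamma$ from Lemma 5.2, and let $\omega$ correspond to $m$ and
$\varepsilon/(\gamma+2)$. We fix positive integers $a$ and $L$ with $e^{a-1}\geq2\omega$
and $\delta L\geq2ma$. Let $\mathcal D$ be the finite set of vectors $(D_1,\dots,D_m)$
of positive integers with
\[
D_i/D_{i+1}\geq\omega\quad(i<m),\qquad D_i\leq2\lceil1/\varepsilon\rceil e^{L+1}\quad(i\leq m).
\]

\emph{The auxiliary polynomials.} Let $(D_1,\dots,D_m)\in\mathcal D$. Each
$\mathcal R_{D_i}$ is a quotient of $V^{\otimes D_i}$. Hence
$\mathcal R_{D_i}\otimes K_v$ has a basis of monomials in the $M_{v,j}$ whose weights are
the jumps of its filtration. The products $M$ of these monomials form a basis of
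$\mathcal S\otimes K_v$, where
$\mathcal S=\mathcal R_{D_1}\otimes\cdots\otimes\mathcal R_{D_m}$. If the factors of $M$
have weights $w_1,\dots,w_m$, we put $w(M)=\sum w_i/D_i$. The mean value of $w(M)$ is
\[
\Lambda_v=\sum_{i=1}^m\frac{\lambda_v(\mathcal R_{D_i})}{D_i},
\]
and $\sum_v\Lambda_v\geq m\lambda_0$ by Lemma 5.1.

We call $M$ \emph{bad} if $w(M)<\Lambda_v-\varepsilon m$. For a random $M$, the numbers
$w_i/D_i$ are independent and lie in $[-B,B]$. By Chebyshev's inequality, the proportion
of bad monomials is at most $B^2/(\varepsilon^2m)$.

Let $\mathcal S'\subset\mathcal S$ consist of the elements in whose expansion no bad
monomial occurs, for every finite $v\in S$. By (\ref{choice}),
$\dim\mathcal S'\geq\frac12\dim\mathcal S$. Fix a basis of $\mathcal S'$ represented by
polynomials with integer coefficients. The coefficients of the bad monomials at $\infty$
are linear forms on $\mathcal S'$, defined over $K_\infty$. By (\ref{choice}) again,
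Theorem 4.1 applies to them with $\eta=\varepsilon$. It gives a non-zero subspace
$\mathcal K\subset\mathcal S'$. We fix a non-zero $P_0\in\mathcal K$, and take the closed
set attached to $P_0$ by Lemma 5.2. Let $Z'$ be the union of these closed sets over all
elements of $\mathcal D$.

\emph{The points.} The set $\{k:y_k\in Z\setminus Z'\}$ still has upper Banach density
$\delta$. Hence arbitrarily remote intervals of length $L$ contain at least $ma$ of its
elements. From such an interval we choose $k_1<\cdots<k_m$ with $k_{i+1}-k_i\geq a$. We
now write $Q_i$ and $y_i$ for $Q_{k_i}$ and $y_{k_i}$, and put
\[
\mathbf y=(y_1,\dots,y_m),\qquad H=\lceil1/\varepsilon\rceil\log Q_m,\qquad
D_i=\lceil H/\log Q_i\rceil .
\]
Then $H\leq D_i\log Q_i\leq(1+\varepsilon)H$, and $(D_1,\dots,D_m)\in\mathcal D$. We can
make $H$ as large as we please. Since $\mathcal D$ is finite, the implied constants below
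do not depend on $H$.

By Lemma 5.2 there is $\mathfrak d$, with $\sum s_i/D_i<\varepsilon/(\gamma+2)$, such that
$\mathfrak dP_0(\mathbf y)\neq0$. We apply Theorem 4.1 with $U=2BmH$. The vectors it
provides span $\mathcal K$. For one of them, say $P$, the number $\mathfrak dP(\mathbf y)$
is therefore a non-zero integer.

\emph{The estimate.} In the $i$-th block, $\mathfrak d$ is a differential operator of
order at most $s_i$, whose coefficients are polynomials of degree at most $(\gamma+1)s_i$.
Deleting at most $s_i$ factors from a monomial changes its weight by at most $Bs_i$. So by
(\ref{small}), for each basis monomial $M$ at $v$,
\begin{align*}
\log|\mathfrak dM(\mathbf y)|_v
&\leq\sum_{i=1}^m\big(-w_i+(\gamma+2)Bs_i\big)\log Q_i+O(1)\\
&\leq-w(M)H+2B\varepsilon mH+O(1).
\end{align*}
For finite $v$, the coefficients of $P$ are bounded at $v$, and no bad monomial occurs.
For $v=\infty$, all coefficients are $\ll e^{10B\varepsilon mH}$. Those of the bad
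monomials are at most $e^{-2BmH}$, while always $w(M)\geq\Lambda_\infty-2Bm$. Since
$\mathfrak d$ preserves the ideal of $Z^m$, we may use each of these expansions to compute
$\mathfrak dP(\mathbf y)$. We obtain
\[
0\leq\sum_{v\in S}\log|\mathfrak dP(\mathbf y)|_v
\leq-mH\Big(\lambda_0-\big((2B+1)|S|+10B\big)\varepsilon\Big)+O(1).
\]
For large $H$ this contradicts (\ref{choice}).
\end{proof}

\begin{theorem}
Let $\varepsilon>0$. There is a finite union of proper subspaces of $\Q^n$ outside which
the solutions $x\in\Z^n$ of
\begin{equation}\label{product}
\prod_{v\in S}\prod_{i=1}^n|L_{v,i}(x)|_v\leq|x|^{-\varepsilon},\qquad |x|\geq3,
\end{equation}
have their heights $|x|$ in a thin set.
\end{theorem}
\begin{proof}
Put $\ell=n|S|$ and $Q=|x|$. For large $Q$ the numbers
\[
\min\Big\{-\frac{\log|L_{v,i}(x)|_v}{\log Q},\ 2\ell+\varepsilon\Big\}
\]
are at least $-2$, and their sum is at least $\varepsilon$. We round them down to multiples
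of $\varepsilon/(2\ell)$. This shows that $x$ satisfies one of finitely many systems
(\ref{system}) with $\sum c_{v,i}\geq\varepsilon/2$.
\end{proof}

\begin{rem}
The thin set is needed because Theorem 4.1 concerns a fixed matrix. The degrees $D_i$, and
hence the ratios $\log Q_m/\log Q_i$, must stay bounded while $H\to\infty$.
\end{rem}

\section{Applications and examples}
\begin{corollary}
Let $\theta_0,\dots,\theta_n\in\Omega$ be linearly independent over $\Q$, and let
$\varepsilon>0$. The set of $X\geq3$ for which
\[
0<|x|\leq X,\qquad|x_0\theta_0+\cdots+x_n\theta_n|\leq X^{-n-\varepsilon}
\]
has a solution $x\in\Z^{n+1}$ is thin.
\end{corollary}
\begin{proof}
We use induction on $n$. For $n=0$ the set is bounded. For $n\geq1$ we apply Theorem 6.1 to
the forms $\sum x_i\theta_i,x_1,\dots,x_n$, with weights $n+\varepsilon,-1,\dots,-1$. This
leaves the solutions in a proper subspace $W$. In a basis of $W\cap\Z^{n+1}$ their
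coordinates are $\ll X$, and the coefficients of the linear form are still linearly
independent over $\Q$. So the induction hypothesis applies to them.
\end{proof}

\begin{corollary}
Let $\theta\in\Omega$ be real and transcendental, of degree $\nu$ over $\mathbf F$. Let
$d\geq1$ and $\varepsilon>0$. Then (\ref{twosided}) holds for all $X$ outside a thin set,
and the upper bound is met by a real $\beta$ of degree exactly $d$. Moreover
\[
d+1\leq\mu_d(\theta)\leq20\,\nu d .
\]
\end{corollary}
\begin{proof}
If $H(\beta)\leq X$ and $|\theta-\beta|\leq X^{-d-1-\varepsilon}$, then the minimal
polynomial of $\beta$ is $\ll X^{-d-\varepsilon}$ at $\theta$. So the lower bound in
(\ref{twosided}) follows from Corollary 7.1.

For the upper bound we argue as Davenport and Schmidt~\cite{DS69} do. Let $\delta>0$ be
small. Let $Y$ be large, and outside the thin set that Corollary 7.1 attaches to
$1,\theta,\dots,\theta^d$ and $\delta$. The real polynomials of degree at most $d$ with
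$|P|\leq Y$ and $|P(\theta)|\leq Y^{-d}$ form a convex body of volume $\gg1$, whose first
minimum is at least $Y^{-\delta}$. By Minkowski's second theorem, its last minimum is
$\ll Y^{d\delta}$. Hence there is an integer polynomial $P(T)\equiv T^d+2\pmod4$ of degree
$d$ with
\[
P(T)=Y^{1+2d\delta}(T-\theta)+E(T),\qquad |E|\ll Y^{1+d\delta},\quad
|E(\theta)|\ll Y^{-d+d\delta}.
\]
It is irreducible over $\Q$ by Eisenstein's criterion, and it takes opposite signs at
$\theta\pm Y^{-d-1}$. So it has a real root $\beta$ of degree $d$, with
$|\theta-\beta|<Y^{-d-1}$ and $H(\beta)\leq Y^{1+3d\delta}$. Taking $X=Y^{1+3d\delta}$
completes the proof of (\ref{twosided}), and gives $\mu_d(\theta)\geq d+1$.

Finally, we apply Theorem 4.1 to the row $(1,\theta,\dots,\theta^{N-1})$, with $N=10\nu d$
and $\eta=1/(10d)$. We view $\mathcal K$ as a space of polynomials. Let $\beta$ have degree
at most $d$ and large height $H$, with $|\theta-\beta|\leq1$. Then $\beta$ is not a common
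root of $\mathcal K$. So for all large $U$ there is an integer polynomial $P$ of degree less
than $N$ with
\[
P(\beta)\neq0,\qquad|P|\leq e^{U/(2d)},\qquad|P(\theta)|\leq e^{-U}.
\]
Liouville's inequality gives $|P(\beta)|\geq cH^{-N}e^{-U/2+U/(2d)}$, with $c>0$ independent
of $\beta$ and $U$. We choose $U$ with $e^{U/2}=2H^N/c$. Then
$|P(\theta)|\leq\frac12|P(\beta)|$, whence $|P(\beta)|\ll e^{U/(2d)}|\theta-\beta|$. It
follows that $|\theta-\beta|\gg H^{-2N}$.
\end{proof}

For example, Corollary 7.2 applies to $\sqrt[3]{1+e}$, and to the real root of
$T^5+T=J_0(1)$, where $J_0$ is the Bessel function. It also applies to $e^\gamma$ for every
real algebraic $\gamma\neq0$. Thus, for $X$ outside a thin set, the least value of
$|\gamma-\log\beta|$ over the positive algebraic $\beta$ of degree at most $d$ and height at
most $X$ lies between $X^{-d-1-\varepsilon}$ and $X^{-d-1+\varepsilon}$.

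Since $\Omega$ is algebraically closed, some classical transcendence proofs now give
transcendence over the field of $E$-values. The following argument is that of Adamczewski
and Bugeaud~\cite{AB}.

\begin{corollary}
Let $\theta$ be a real irrational number. Suppose that, for some constant $C$ and all
$\ell\geq1$, its expansion in an integer base $b\geq2$ contains at most $C\ell$ distinct
blocks of length $\ell$. Then $\theta\notin\Omega$. This applies to Sturmian numbers and to
irrational automatic numbers.
\end{corollary}
\begin{proof}
Let $\|\cdot\|$ be the distance to the nearest integer. By the box principle, for each
$\ell$ there are $r\geq0$ and $s\geq1$ with $r+s\leq C\ell$ and
$\|b^r(b^s-1)\theta\|\leq b^{-\ell}$. If $s<\ell/4$, we replace $s$ by a multiple lying in
$[\ell/4,\ell/2]$. In all cases we obtain $x=(b^{r+s},b^r,x_3)\in\Z^3$ with
\[
s\geq\ell/4,\qquad r+s\leq(C+1)\ell,\qquad|\theta x_1-\theta x_2-x_3|\leq b^{-\ell/2}.
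\]

Suppose that $\theta\in\Omega$. We take the forms $x_1,x_2,\theta x_1-\theta x_2-x_3$ at
$\infty$, and $x_1,x_2,x_3$ at the primes dividing $b$. For large $\ell$, the vector $x$
satisfies (\ref{product}) with $\varepsilon=1/(3C+3)$. Since $\log\log|x|=\log\ell+O(1)$,
the heights do not form a thin set. By Theorem 6.2, infinitely many of the $x$ satisfy one
non-trivial rational relation $a_1x_1+a_2x_2+a_3x_3=0$. Dividing by $x_1$ and letting
$\ell\to\infty$ gives $a_1+a_3\theta=0$. Hence $a_1=a_3=0$, and then $a_2=0$, a
contradiction.
\end{proof}

Our last example is Champernowne's number $\theta=0.123456789101112\dots$, for which we use
Mahler's approximations~\cite{Ma37}. Let $N_k$ be the total number of digits of
$1,2,\dots,10^k-1$. The fractional part of $10^{N_{k-1}}\theta$ differs by
$O(10^{N_{k-1}-N_k})$ from
\[
\sum_{j\geq0}\frac{10^{k-1}+j}{10^{k(j+1)}}
=\frac{10^{k-1}}{10^k-1}+\frac1{(10^k-1)^2}.
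\]
Put $q_k=10^{N_{k-1}}(10^k-1)^2$. Since $N_k/N_{k-1}\to10$, we have
$\|q_k\theta\|<q_k^{-8}$ for large $k$, and $\log q_{k+1}/\log q_k\to10$. So the $q_k$ do not
form a thin set, and $\theta\notin\Omega$ by Corollary 7.1. Together with the
Lindemann--Weierstrass theorem, this gives the example stated in the introduction.

\end{document}
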